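# Kellerer's theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every family of probability measures on $\mathbb R^d$, or on a separable Banach space, that increases in convex order is the family of marginals of a Markov martingale. Kellerer proved this for $d=1$ in 1972. The result follows from a general principle: if closed nonempty sets of couplings are stable under composition, one can select from them the two-time laws of a Markov process. No regularity of the marginals or of the kernels is needed. We also obtain Markov versions of the Kamae–Krengel theorem, of Lisini's theorem, and of the superposition principle for Fokker–Planck equations without any uniqueness assumption.

## 1. Introduction

Let $(X_t)_{t\in T}$ be a process indexed by a totally ordered set, and put $\mathcal F_s=\sigma(X_r:r\le s)$. The process is *Markov* if
$$
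\operatorname{Law}(X_t\mid\mathcal F_s)=\operatorname{Law}(X_t\mid X_s)\qquad\text{for all }s<t. \tag{1}
$$
A family $(\mu_t)$ of probability measures with finite first moments is a *peacock* if $t\mapsto\int\varphi\,d\mu_t$ is nondecreasing for every continuous convex $\varphi$. The marginals of a martingale form a peacock. Kellerer [Ke] proved that every peacock on $\mathbb R$ comes from a Markov martingale.

Whether this holds on $\mathbb R^d$ for $d\ge2$ has, to our knowledge, remained open. Boubel and Juillet [BJ1] list it as an open problem, with the definition (1).

### Previous results

Strassen [St] settled the case of discrete time. In continuous time, Doob [Do] (for compact state spaces) and Hirsch and Roynette [HR] (on $\mathbb R^d$) constructed martingales with given marginals, without the Markov property.

The obstacle is that composition of couplings is not jointly continuous, so a limit of Markov laws need not be Markov. On the line this is overcome by using Lipschitz kernels [Ke, BHS] or increasing kernels [BJ1]. Juillet [Ju] showed that the Lipschitz kernels need not exist in the plane.

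The strongest multidimensional result is due to Pammer, Robinson and Schachermayer [PRS]. For a weakly continuous, square-integrable peacock on $\mathbb R^d$, they construct a strong Markov martingale diffusion with the *regularized* marginals $\mu_t*\mathcal N(0,\varepsilon(t+\delta)I)$, where $\varepsilon,\delta>0$.

They also give peacocks on $\mathbb R^4$ that admit no Markov martingale in a stronger sense, in which $\mathcal F_s$ is replaced by its completed *right-continuous* augmentation. (See the conventions in their §1 and the proof of their Proposition 4.2.) These examples do not decide the question for (1).

### New results

**Theorem 1.** *Let $E$ be a separable Banach space, $T$ a totally ordered set, and $(\mu_t)_{t\in T}$ a peacock on $E$. There is a Markov martingale $(X_t)_{t\in T}$ with $X_t\sim\mu_t$ for every $t$.*

*If $E=\mathbb R^d$, $T=[0,\infty)$ and $t\mapsto\mu_t$ is weakly right-continuous, then $X$ can be taken càdlàg. In that case (1) also holds for the right-continuous augmented filtration at all but countably many times $s$.*

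The exceptional times in the last sentence cannot be avoided, even for $d=2$ (Example 9).

Theorem 1 is a case of a general selection principle. Let $T\subseteq\mathbb R$, and let $\mu_t$ be a probability measure on a Polish space $E_t$ for each $t\in T$. We use the following notation.

- $\Pi(\mu_s,\mu_t)$ is the weakly compact set of couplings of $\mu_s$ and $\mu_t$.
- For $\pi\in\Pi(\mu_s,\mu_t)$ and $\pi'\in\Pi(\mu_t,\mu_u)$, the *composition* $\pi'\circ\pi$ is the law of $(X,Z)$, where $(X,Y,Z)$ is a Markov chain with $(X,Y)\sim\pi$ and $(Y,Z)\sim\pi'$.
- If $P$ is the law of a process, $P_{[t]}$ is the law that agrees with $P$ on the times $\le t$ and on the times $\ge t$, and makes these two parts conditionally independent given $X_t$.
- For finite $R\subseteq T$, the law $P_{[R]}$ is obtained by performing this operation at the points of $R$ in increasing order. Under $P_{[R]}$, the sequence $(X_r)_{r\in R}$ is a Markov chain whose consecutive pairs have the same laws as under $P$.

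**Theorem 2.**

*(a) For $s<t$ in $T$, let $\Gamma_{st}\subseteq\Pi(\mu_s,\mu_t)$ be nonempty and weakly closed. Suppose $\Gamma_{tu}\circ\Gamma_{st}\subseteq\Gamma_{su}$ whenever $s<t<u$. Then there is a Markov process with $\operatorname{Law}(X_s,X_t)\in\Gamma_{st}$ for all $s<t$.*

*(b) For every law $P$ on $\prod_tE_t$, the net $(P_{[R]})_R$, directed by inclusion, has a Markov cluster point for convergence of finite-dimensional distributions.*

Markov limits as in (b) were previously obtained for the quantile process on $\mathbb R$ [BJ1] and for classes of Gaussian processes [Le]. Section 5 gives three further applications. Two of them address other questions of Boubel and Juillet.

### Method

We start from the scheme by which Miller [Mi] lifts a causal evolution of measures to a measure on causal curves. He parametrizes by a time function, glues order-respecting couplings conditionally independently along finite partitions, and takes a limit using the compactness supplied by the fixed marginals. Related schemes appear in [Ke, Li].

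The approximations in this scheme are Markov at the partition times, but an arbitrary limit can lose that property. We show that some limit always keeps it. The reason is a fact about Hilbert spaces.

**Theorem 3.** *Let $T\subseteq\mathbb R$ and let $(H_t)_{t\in T}$ be separable Hilbert spaces. For $s<t$, let $K_{st}$ be a nonempty set of linear contractions $H_s\to H_t$ that is compact in the weak operator topology. Suppose*
$$K_{tu}K_{st}\subseteq K_{su}\qquad(s<t<u).$$
*Then there are $A_{st}\in K_{st}$ with $A_{tu}A_{st}=A_{su}$ for all $s<t<u$.*

The proof borrows two classical devices. One is passage to a minimal compact subsystem, as in the Ellis–Numakura lemma. The other is the use of points of weak-to-norm continuity, as in Namioka's work on joint continuity [Na]. These handle countably many times. The remaining times are handled by the *skeletons* defined below, across whose gaps almost no norm can be lost.

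## 2. Proof of Theorem 3

Sets of operators carry the weak operator topology. The contractions between two separable Hilbert spaces form a compact metrizable space, and composition is separately continuous.

Call a family satisfying the hypotheses of Theorem 3 a *system*. By compactness, the intersection of a chain of systems is a system. By Zorn's lemma we may therefore assume, throughout this section, that $K$ is **minimal**:

> If $L$ is a system and $L_{st}\subseteq K_{st}$ for all $s<t$, then $L=K$.

We shall prove that every $K_{st}$ is a singleton, which implies the theorem.

### 2.1. Preliminaries

Put $K_{tt}=\{I\}$. For $s\le t$, $x\in H_s$ and $y\in H_t$, define
$$\rho(x,y)=\min_{A\in K_{st}}\|Ax-y\|.$$
The times will always be clear from the context. The minimum exists because $K_{st}x$ is weakly compact.

The function $\rho$ is $1$-Lipschitz in each variable. It is weakly lower semicontinuous in $y$, since its sublevel sets are sums of $K_{st}x$ and a closed ball. For vectors $x,y,z$ at times $s\le t\le u$, the estimate $\|BAx-z\|\le\|Ax-y\|+\|By-z\|$ gives
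$$\rho(x,z)\le\rho(x,y)+\rho(y,z).\tag{2}$$

Call $A\in K_{st}$ *regular* if, for every $x\in H_s$, the map $B\mapsto Bx$ from $K_{st}$ to $(H_t,\|\cdot\|)$ is continuous at $A$.

**Lemma 4.** *(a) Every $K_{st}$ contains a regular operator. (b) For $s<t<u$, the set $K_{tu}K_{st}$ is dense in $K_{su}$.*

*Proof.* (a) For fixed $x$, the function $B\mapsto\|Bx\|$ is lower semicontinuous on the compact metrizable space $K_{st}$. Its continuity points therefore form a residual set. By Baire's theorem, some $A$ is a continuity point for all $x$ in a countable dense subset of $H_s$.

If $B_n\to A$, then for these $x$ we have $B_nx\rightharpoonup Ax$ and $\|B_nx\|\to\|Ax\|$. Hence $B_nx\to Ax$ in norm. Since the operators are contractions, this extends to all $x$.

(b) Fix $t$. Put $L_{su}=\overline{K_{tu}K_{st}}$ if $s<t<u$, and $L_{su}=K_{su}$ otherwise. By separate continuity, $L$ is a system contained in $K$. Hence $L=K$. ∎

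### 2.2. Skeletons

Let $J$ be a set of the form $T\cap(\text{interval})$ with least element $s$, and let $s\in S\subseteq J$. A *gap* of $S$ is a real open interval $(p,q)$, with $p,q\in S$, that contains no point of $S$ but some point of $T$. Gaps are pairwise disjoint, so there are at most countably many. We say that $S$ *spans* $J$ if every point of $J\setminus S$ lies in a gap. In that case $S$ contains the greatest element of $J$, if there is one.

**Definition.** Let $\varepsilon>0$, and let $e$ be a finite positive Borel measure on $\mathbb R$. An *$\varepsilon$-skeleton on $J$ with error $e$* consists of a set $S$ spanning $J$ and vectors $x_t\in H_t$, $t\in S$, such that:

- **(S1)** $\rho(x_t,x_u)\le e((t,u])$ for all $t<u$ in $S$.
- **(S2)** Every gap $(p,q)$ satisfies $q-p\le\varepsilon$, and $\|x_p\|^2-\|Bx_p\|^2\le\varepsilon^2$ for *all* $B\in K_{pq}$.
- **(S3)** For every gap $(p,q)$ there is a *regular* $A\in K_{pq}$ with $\|Ax_p-x_q\|\le e(\{q\})$.

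The skeleton is *exact* if $e=0$.

The definition also makes sense for $k$-tuples $x_t\in H_t^k$, with the Hilbert sum norm and with operators acting diagonally. Each component of an exact $\varepsilon$-skeleton of tuples is an exact $\varepsilon$-skeleton. For (S2), this holds because the loss of squared norm is a sum of nonnegative losses, one for each component.

**Lemma 5 (existence).** *For every $k\ge1$, $x\in H_s^k$ and $\varepsilon>0$, there is an exact $\varepsilon$-skeleton on $J$ with $x_s=x$.*

*Proof.* Consider exact $\varepsilon$-skeletons with $x_s=x$ on initial segments $I$ of $J$. One example is $I=S=\{s\}$. Order them by extension: $I\subseteq I'$, $S'\cap I=S$, and the vectors agree on $S$.

The union of a chain is again such a skeleton, because its gaps are exactly the gaps of the members of the chain. By Zorn's lemma there is a maximal element $(I,S,(x_r))$. Suppose that $J'=J\setminus I$ is nonempty.

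For $t\in J'$ put
$$C_t=\bigcap_{r\in S}K_{rt}x_r .$$
By exactness, the nonempty weakly compact sets $K_{rt}x_r$ decrease as $r$ increases. So $C_t$ is nonempty and weakly compact. Moreover,
$$K_{tu}C_t\subseteq C_u\qquad(t<u\text{ in }J').\tag{3}$$

If $J'$ has a least element $t$, add $t$ to $I$ and to $S$, with any $x_t\in C_t$. Since $S$ spans $I$, this creates no new gap. This contradicts maximality.

Otherwise, choose $t_1>t_2>\cdots$ in $J'$ such that every element of $J'$ exceeds some $t_n$. This sequence converges in $\mathbb R$, so $t_n-t_{n+1}\to0$. Let $y_n$ be an element of least norm in $C_{t_n}$, and put $m_n=\|y_n\|$. By (3), $m_n\le m_{n+1}\le\|x\|$. Let $m=\lim m_n$.

Choose regular operators $A_n\in K_{t_{n+1}t_n}$. For $N>n$, the vector
$$z_n^N=A_nA_{n+1}\cdots A_{N-1}y_N$$
belongs to $C_{t_n}$ and has norm at most $m$. Take a diagonal subsequence of $N$ along which $z_n^N$ converges weakly for every $n$. The limits satisfy
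$$z_n\in C_{t_n},\qquad \|z_n\|\le m,\qquad z_n=A_nz_{n+1}.$$
For every $B\in K_{t_{n+1}t_n}$ we have $Bz_{n+1}\in C_{t_n}$, and hence
$$\|z_{n+1}\|^2-\|Bz_{n+1}\|^2\le m^2-m_n^2 .$$

Choose $n_0$ so that $m^2-m_n^2\le\varepsilon^2$ and $t_n-t_{n+1}\le\varepsilon$ for all $n\ge n_0$. Add these $t_n$ to $S$, with $x_{t_n}=z_n$. The enlarged set spans $J\cap(-\infty,t_{n_0}]$, and every new gap has the form $(t_{n+1},t_n)$. Conditions (S1)–(S3) hold with $e=0$. This again contradicts maximality, so $I=J$. ∎

For $s<u$, $x\in H_s$ and $\varepsilon>0$, let $D_{su}(x,\varepsilon)$ be the set of $A\in K_{su}$ for which some exact $\varepsilon$-skeleton on $T\cap[s,u]$ has $x_s=x$ and $x_u=Ax$.

**Lemma 6 (density).** *$D_{su}(x,\varepsilon)$ is dense in $K_{su}$.*

*Proof.* Define
$$L_{su}=\bigcap_{x\in H_s,\ \varepsilon>0}\overline{D_{su}(x,\varepsilon)} .$$
By minimality, it suffices to show that $L$ is a system.

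Given $(x^1,\varepsilon_1),\dots,(x^k,\varepsilon_k)$, apply Lemma 5 on $T\cap[s,u]$ to the tuple $(x^1,\dots,x^k)$, with $\varepsilon=\min_j\varepsilon_j$. By exactness, a single $A\in K_{su}$ maps the initial tuple to the final one. This $A$ belongs to every $D_{su}(x^j,\varepsilon_j)$. By compactness, $L_{su}\neq\emptyset$.

Now let $s<t<u$, $A\in L_{st}$ and $B\in L_{tu}$. Fix $x$ and $\varepsilon$. Exact skeletons that agree at their common endpoint $t$ can be concatenated. Therefore
$$A'\in D_{st}(x,\varepsilon),\quad B'\in D_{tu}(A'x,\varepsilon)\quad\Longrightarrow\quad B'A'\in D_{su}(x,\varepsilon).$$
Keep $A'$ fixed and let $B'\to B$. This gives $BA'\in\overline{D_{su}(x,\varepsilon)}$. Then let $A'\to A$, which gives $BA\in\overline{D_{su}(x,\varepsilon)}$. Only separate continuity has been used. Hence $BA\in L_{su}$. ∎

**Lemma 7 (refinement).** *Let $(S,(x_t))$ be an $\varepsilon$-skeleton on $J$ with error $e$, and let $\varepsilon',\delta>0$. There is an $\varepsilon'$-skeleton on $J$, with index set $S'\supseteq S$ and the same vectors on $S$, whose error $e'\ge e$ satisfies $e'(\mathbb R)\le e(\mathbb R)+\delta$.*

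*Proof.* For each gap $(p,q)$ choose $\delta_q>0$, with $\sum_q\delta_q\le\delta$. Obtain $e'$ from $e$ by adding an atom of mass $\delta_q$ at each such $q$.

Fix a gap $(p,q)$, and let $A$ be the regular operator from (S3). By Lemma 6 and regularity, there is $A'\in D_{pq}(x_p,\varepsilon')$ with $\|A'x_p-Ax_p\|\le\delta_q$. So there is an exact $\varepsilon'$-skeleton $(y_t)$ on $T\cap[p,q]$ with
$$y_p=x_p,\qquad\|y_q-x_q\|\le e'(\{q\}).\tag{4}$$
Add its times in $(p,q)$ to $S$, with $x_t=y_t$, and leave $x_q$ unchanged. Doing this in every gap defines $S'$.

The set $S'$ spans $J$, and its gaps are the gaps of the inserted skeletons. Thus (S2) holds with $\varepsilon'$, and (S3) holds with $e'$ by (4).

It remains to check (S1). If $t$ was inserted into $(p,q)$, then
$$\rho(x_p,x_t)=0,\qquad\rho(x_t,x_q)\le e'(\{q\}).\tag{5}$$
Let $t<u$ in $S'$. If both were inserted into the same gap, then $\rho(x_t,x_u)=0$. Otherwise, let $t^+$ be the least point of $S$ that is $\ge t$, and let $u^-$ be the greatest point of $S$ that is $\le u$. Then $t\le t^+\le u^-\le u$. By (2), (5) and (S1) for $S$,
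$$\rho(x_t,x_u)\le e'((t,t^+])+e((t^+,u^-])+0\le e'((t,u]).\qquad∎$$

### 2.3. Filling in all times

**Lemma 8.** *Let $s\in T$, $x\in H_s$, $\delta>0$ and $J=T\cap[s,\infty)$. There are vectors $x_t\in H_t$, $t\in J$, with $x_s=x$, and a positive measure $e$ of mass at most $\delta$, such that*
$$\rho(x_t,x_u)\le e((t,u])\qquad\text{for all }t<u\text{ in }J.\tag{6}$$

*Proof.* Start with an exact $1$-skeleton from Lemma 5, and apply Lemma 7 repeatedly. This gives $\frac1n$-skeletons on sets $S_1\subseteq S_2\subseteq\cdots$, with consistent vectors, whose errors increase to a measure $e$ of mass at most $\delta$. Each of them is also a $\frac1n$-skeleton with error $e$. In particular, (6) holds on $S=\bigcup_nS_n$.

Fix $t\in J\setminus S$, and let $(p_n,q_n)$ be the gap of $S_n$ containing $t$. Then $p_n\uparrow t$ and $q_n\downarrow t$. By Lemma 4(b), the regular operator that (S3) assigns to this gap is a limit of products in $K_{tq_n}K_{p_nt}$. By regularity, these products converge in norm on $x_{p_n}$. Hence there is
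$$y_n\in K_{p_nt}x_{p_n}\qquad\text{with}\qquad\rho(y_n,x_{q_n})\le e(\{q_n\})+\tfrac1n .$$

Let $r<t<r'$ with $r,r'\in S$. For large $n$ we have $r\le p_n$ and $q_n\le r'$, so (2) gives
$$\rho(x_r,y_n)\le e((r,t)),\qquad\rho(y_n,x_{r'})\le e((t,r'])+\tfrac1n .\tag{7}$$
In particular, $(y_n)$ is bounded. Pass to a subsequence with $y_n\rightharpoonup y$. By weak lower semicontinuity,
$$\rho(x_r,y)\le e((r,t))\qquad(r\in S,\ r<t).\tag{8}$$

We claim that $y_n\to y$ in norm. Put $\eta_k=e((p_k,t))$. These open intervals decrease to the empty set, so $\eta_k\to0$. By (7),
$$\limsup_n\|y_n\|\le\|x_{p_k}\|+\eta_k .$$
For $B\in K_{p_kt}$, take any $C\in K_{tq_k}$. Condition (S2) gives
$$\|Bx_{p_k}\|\ge\|CBx_{p_k}\|\ge\|x_{p_k}\|-\tfrac1k .$$
Together with (8), this yields $\|y\|\ge\|x_{p_k}\|-\frac1k-\eta_k$. Therefore
$$\limsup_n\|y_n\|\le\|y\|+\tfrac1k+2\eta_k\qquad\text{for every }k.$$
So $\limsup_n\|y_n\|\le\|y\|$, which with weak convergence proves the claim.

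Set $x_t=y$. Norm convergence lets us pass to the limit in the second inequality of (7), so $\rho(x_t,x_{r'})\le e((t,r'])$.

Do this for every $t\in J\setminus S$. Then (6) holds whenever at least one of the two times lies in $S$. If $t<u$ both lie outside $S$, some point of $S$ lies between them, because $q_n\downarrow t$. In that case (6) follows from (2). ∎

**End of the proof of Theorem 3.** Fix $s$, $x\in H_s$ and $\delta>0$, and take $(x_t)$ and $e$ from Lemma 8. For $t<u$ define
$$
L_{tu}=\begin{cases}\{B\in K_{tu}:\ \|Bx_t-x_u\|\le e((t,u])\},&t\ge s,\\[2pt] K_{tu},&t<s.\end{cases}
$$
These sets are closed, and they are nonempty by (6). They are stable under composition because $e$ is additive and the operators are contractions. By minimality, $L=K$.

Consequently $\|Bx-B'x\|\le2\delta$ for all $u>s$ and all $B,B'\in K_{su}$. Since $\delta$ and $x$ were arbitrary, $B=B'$. ∎

## 3. Proof of Theorem 2

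**(a)** Let $H_t=L^2(\mu_t)$, which is separable. To $\pi\in\Pi(\mu_s,\mu_t)$ associate the contraction $U_\pi:H_s\to H_t$ given by
$$\langle U_\pi f,g\rangle=\int f(x)g(y)\,\pi(dx,dy).$$
Thus $(U_\pi f)(Y)=\mathbb E[f(X)\mid Y]$ when $(X,Y)\sim\pi$, and $U_{\pi'\circ\pi}=U_{\pi'}U_\pi$.

The map $\pi\mapsto U_\pi$ is injective. It is continuous because bounded continuous functions are dense in $L^2$. Since $\Pi(\mu_s,\mu_t)$ is compact, the map is a homeomorphism onto its image. In particular, composition of couplings is separately continuous.

Apply Theorem 3 to $K_{st}=\{U_\pi:\pi\in\Gamma_{st}\}$. We obtain $\pi_{st}\in\Gamma_{st}$ with
$$\pi_{tu}\circ\pi_{st}=\pi_{su}\qquad(s<t<u).$$
For $t_0<\dots<t_n$, take the law of the Markov chain with consecutive pair laws $\pi_{t_{i-1}t_i}$. The displayed identity makes these laws consistent. Kolmogorov's extension theorem gives a process with these finite-dimensional distributions. It satisfies (1) by the monotone class theorem.

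**(b)** Let $\mu_t$ be the marginals of $P$. Write $\pi^R_{st}$ for the composition of the consecutive two-time laws of $P$ along $\{s\}\cup(R\cap(s,t))\cup\{t\}$. Put
$$\Gamma_{st}=\bigcap_{R_0}\overline{\{\pi^R_{st}:R\supseteq R_0\}},$$
where $R_0$ and $R$ range over finite subsets of $T$. These sets are nonempty and compact.

If $R,R'\supseteq R_0$, then $\pi^{R'}_{tu}\circ\pi^R_{st}=\pi^{R''}_{su}$, where
$$R''=R_0\cup(R\cap(s,t))\cup\{t\}\cup(R'\cap(t,u)).$$
Separate continuity now gives $\Gamma_{tu}\circ\Gamma_{st}\subseteq\Gamma_{su}$. Let $Q$ be a Markov law given by (a).

Fix $R_0$ and $F=\{t_0<\dots<t_n\}$. For $\pi_i\in\Pi(\mu_{t_{i-1}},\mu_{t_i})$, let $G(\pi_1,\dots,\pi_n)$ be the law of the Markov chain with these pair laws. For bounded continuous $f_i$,
$$\int f_0\otimes\cdots\otimes f_n\,dG=\big\langle f_n,\ U_{\pi_n}\big(f_{n-1}\cdots U_{\pi_2}(f_1U_{\pi_1}f_0)\cdots\big)\big\rangle .$$
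These integrals determine the weak topology on the compact set of laws with the given marginals. Hence $G$ is separately continuous.

If $\pi_i=\pi^{R_i}_{t_{i-1}t_i}$ with $R_i\supseteq R_0$, then $G(\pi_1,\dots,\pi_n)$ is the $F$-marginal of $P_{[R]}$ for
$$R=R_0\cup F\cup\bigcup_i\big(R_i\cap(t_{i-1},t_i)\big).$$
Take limits in one variable at a time. It follows that the $F$-marginal of $Q$ lies in the closure of the $F$-marginals of $\{P_{[R]}:R\supseteq R_0\}$. As $F$ and $R_0$ were arbitrary, $Q$ is a cluster point. ∎

## 4. Proof of Theorem 1

We use the two-marginal theorem of Strassen [St], extended to separable Banach spaces by Elton and Hill [EH]. It states that if $\mu$ and $\nu$ have finite first moments and $\mu$ precedes $\nu$ in convex order, then there is a coupling $(X,Y)$ of $\mu$ and $\nu$ with $\mathbb E[Y\mid X]=X$.

**Real index sets.** Suppose $T\subseteq\mathbb R$. Let $\Gamma_{st}$ be the nonempty set of martingale couplings of $\mu_s$ and $\mu_t$. It is defined in $\Pi(\mu_s,\mu_t)$ by the conditions
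$$\int f(x)\,\ell(y-x)\,\pi(dx,dy)=0\qquad(f\in C_b(E),\ \ell\in E^*).$$
The marginals are fixed and have finite first moments, so each integrand is uniformly integrable over $\Pi(\mu_s,\mu_t)$. Hence $\Gamma_{st}$ is closed. By the tower property, a composition of martingale couplings is a martingale coupling.

Theorem 2(a) gives a Markov process with marginals $\mu_t$ such that
$$\mathbb E[X_t\mid\mathcal F_s]=\mathbb E[X_t\mid X_s]=X_s\qquad(s<t).$$

**General index sets.** We reparametrize by a time function. Choose a sequence $(\ell_n)$ in the unit ball of $E^*$ that separates points. Put
$$\varphi(x)=\sum_{n\ge1}2^{-n}\sqrt{1+\ell_n(x)^2},\qquad\tau(t)=\int\varphi\,d\mu_t<\infty .$$
The strict Jensen inequality, applied to each $\ell_n$, shows that
$$\mathbb E[Y\mid X]=X\ \text{ and }\ \mathbb E\varphi(Y)=\mathbb E\varphi(X)\quad\Longrightarrow\quad Y=X\text{ a.s.}\tag{9}$$
The function $\tau$ is nondecreasing. By (9) and the two-marginal theorem, $\tau(s)=\tau(t)$ implies $\mu_s=\mu_t$. So $\nu_{\tau(t)}=\mu_t$ defines a peacock indexed by $\tau(T)\subseteq\mathbb R$. If $Y$ is a Markov martingale with marginals $\nu$, then $X_t=Y_{\tau(t)}$ is a Markov martingale with marginals $\mu$.

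**Path regularity.** Let $E=\mathbb R^d$ and $T=[0,\infty)$, and let $\mu$ be weakly right-continuous. Write $\overline{\mathcal F}_t$ for the completed natural filtration, and put $\mathcal G_t=\bigcap_{u>t}\overline{\mathcal F}_u$.

By backward martingale convergence, $X_{t+1/n}$ converges in $L^1$ to $X_{t+}:=\mathbb E[X_{t+1}\mid\mathcal G_t]$. This variable has law $\mu_t$, and $\mathbb E[X_{t+}\mid X_t]=X_t$. By (9), $X_{t+}=X_t$ a.s. Thus $X$ is a martingale for $(\mathcal G_t)$, which satisfies the usual conditions, and so it has a càdlàg modification. Passing to a modification preserves (1).

The space $L^2(\sigma(X))$ is now separable. Its subspaces $L^2(\mathcal G_s)\ominus L^2(\overline{\mathcal F}_s)$, $s\ge0$, are pairwise orthogonal. So $\mathcal G_s=\overline{\mathcal F}_s$ for all but countably many $s$, and at those times (1) holds with $\mathcal G_s$ in place of $\mathcal F_s$. ∎

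The following planar example uses the branching at time $0$ that underlies the examples of [PRS].

**Example 9.** Let $I_n=[2^n,2^{n+1}]$ for $n\in\mathbb Z$. Let $a(t)$ be the Lebesgue measure of $[0,t]\cap\bigcup_{n\text{ even}}I_n$, and put $b(t)=t-a(t)$. Both functions are continuous, nondecreasing, and positive for $t>0$. Let $\mu_t$ give mass $\frac14$ to each of $(\pm a(t),0)$ and $(0,\pm b(t))$. This is a weakly continuous peacock.

Let $X$ be any martingale with these marginals. On each $I_n$, one coordinate of $X$ has constant second moment, so its increments there vanish a.s. For $t>0$, either coordinate determines the axis on which $X_t$ lies. Hence the event "$X_t$ lies on the first axis" is the same, up to null sets, for all $t>0$.

This event belongs to $\mathcal G_0$ and has probability $\frac12$, while $X_0=0$. So $\operatorname{Law}(X_1\mid\mathcal G_0)\ne\operatorname{Law}(X_1\mid X_0)$.

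## 5. Further consequences

### Increasing processes

Kamae and Krengel [KK] studied increasing processes with given marginals on partially ordered Polish spaces. Boubel and Juillet [BJ1] showed that on $\mathbb R$ the process can be chosen Markov, and asked about the general case.

**Corollary 10.** *Let $E$ be a Polish space with a closed partial order $\preceq$, and let $T\subseteq\mathbb R$. Suppose $t\mapsto\int f\,d\mu_t$ is nondecreasing for every bounded increasing Borel function $f$. Then there is a Markov process with marginals $\mu_t$ such that $X_s\preceq X_t$ a.s. for each $s<t$. If all order intervals $\{z:x\preceq z\preceq y\}$ are compact, every path can be taken increasing.*

*Proof.* Let $\Gamma_{st}$ be the set of couplings concentrated on $\{x\preceq y\}$. It is nonempty by Strassen's theorem for closed orders [St, KKO]. It is closed because the order is closed, and transitivity gives stability under composition. Theorem 2(a) yields a Markov law $Q$ on $E^T$ with the first property.

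Now assume that order intervals are compact. Let $N$ be a measurable subset of $E^T$ containing no increasing path. It depends only on a countable set $D$ of times, which we may take cofinal and coinitial in $T$.

Every increasing path on $D$ extends to an increasing path on $T$. Indeed, each missing value is confined to a compact order interval, and any finite set of order constraints can be met by repeating values taken on $D$. Tychonoff's theorem then gives the extension.

Thus no path in $N$ is increasing on $D$, and so $Q(N)=0$. The increasing paths therefore have outer measure one, and we may take them as the sample space. ∎

The causal order of a globally hyperbolic spacetime is closed and has compact order intervals. So the causal evolutions of measures studied in [Mi] are realized by Markov processes with causally ordered paths.

### Curves in Wasserstein space

Lisini [Li] proved the next statement without the Markov property. Boubel and Juillet [BJ2] obtained the Markov property for $E=\mathbb R$ and $p=2$, and raised the question for more general spaces [BJ1, BJ2].

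**Corollary 11.** *Let $(E,d)$ be a complete separable metric space and $1<p<\infty$. Let $(\mu_t)_{t\in[0,1]}$ be an absolutely continuous curve in the Wasserstein space $(\mathcal P_p(E),W_p)$, with metric speed $|\dot\mu|\in L^p$. There is a Markov process with marginals $\mu_t$ and absolutely continuous paths such that*
$$\mathbb E\int_0^1|\dot X_t|^p\,dt=\int_0^1|\dot\mu_t|^p\,dt .$$

*Proof.* Let $\Gamma_{st}$ consist of the couplings $\pi$ with $\|d\|_{L^p(\pi)}\le\int_s^t|\dot\mu_r|\,dr$. These sets are nonempty and closed. They are stable under composition by Minkowski's inequality. Take $X$ from Theorem 2(a).

For a path $\gamma$ in a metric space, the dyadic energies
$$\mathcal E_n(\gamma)=2^{n(p-1)}\sum_{i=1}^{2^n}d\big(\gamma_{(i-1)2^{-n}},\gamma_{i2^{-n}}\big)^p$$
increase with $n$. We use the standard fact that if they are bounded and the space is complete, then the restriction of $\gamma$ to the dyadics extends to an absolutely continuous curve, with $\int|\dot\gamma|^p=\lim_n\mathcal E_n(\gamma)$.

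By the definition of $W_p$ and Hölder's inequality,
$$\mathcal E_n(\mu)\le\mathbb E\,\mathcal E_n(X)\le\int_0^1|\dot\mu_t|^p\,dt .$$
By monotone convergence, $X$ extends a.s. from the dyadics to an absolutely continuous path with the stated expected energy. Since $X$ is continuous in probability, this extension is a modification of $X$. ∎

### Fokker–Planck equations and Markovian projection

Let $b(t,x)\in\mathbb R^d$ and $a(t,x)\in\mathbb R^{d\times d}$ be Borel, with $a$ symmetric and nonnegative. Put $L_tf=b\cdot\nabla f+\frac12\operatorname{tr}(a\nabla^2f)$. A law on $C([0,1];\mathbb R^d)$ *solves the martingale problem* if
$$M^f_t=f(X_t)-f(X_0)-\int_0^tL_rf(X_r)\,dr$$
is a martingale for every $f\in C_c^\infty(\mathbb R^d)$.

**Corollary 12.** *Let $(\mu_t)_{t\in[0,1]}$ be a weakly continuous family of probability measures solving $\partial_t\mu_t=L_t^*\mu_t$ in distributions. Assume $\int_0^1\!\int(|a|+|b|)\,d\mu_t\,dt<\infty$. Then the martingale problem has a Markov solution with marginals $\mu_t$.*

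Without the word "Markov", this is Trevisan's superposition principle [Tr, Theorem 2.5]. The Markov property was known under additional assumptions. These include restricted uniqueness for the equation [BCR, §2.1], and semigroup or entropy hypotheses [ABG]. Under further hypotheses, [BCR] also obtains the strong Markov property, which we do not claim.

*Proof.* Let $\mathcal K$ be the set of solutions with marginals $\mu_t$. It is nonempty by [Tr].

*$\mathcal K$ is closed.* Let $s<u$, and let $G$ be a bounded continuous function of the path up to time $s$. Approximate $Lf$ in $L^1(\mu_r\,dr)$ by bounded continuous functions. On the closed set of laws with marginals $\mu_t$, this exhibits $P\mapsto\mathbb E_P[(M^f_u-M^f_s)G]$ as a uniform limit of continuous functions.

*$\mathcal K$ is tight.* Under $P\in\mathcal K$ we have $X_t=X_0+\int_0^tb\,dr+N_t$, where $N$ is a continuous martingale with $\langle N\rangle_t=\int_0^ta\,dr$. Split $b\,dr$ and $dN$ according to whether $(|a|+|b|)(r,X_r)\le k$. This gives $X=X_0+Y^k+Z^k$. By the Burkholder–Davis–Gundy inequalities,
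$$\mathbb E_P|Y^k_t-Y^k_s|^4\le C_k|t-s|^2,\qquad\mathbb E_P\sup_t|Z^k_t|\le C(\eta_k+\sqrt{\eta_k}),$$
where
$$\eta_k=\iint_{\{|a|+|b|>k\}}(|a|+|b|)\,d\mu_r\,dr\longrightarrow0 .$$
These bounds do not depend on $P$. Kolmogorov's criterion applied to $Y^k$ shows that the modulus of continuity of $X$ tends to zero in probability, uniformly over $\mathcal K$. The initial law is fixed, so $\mathcal K$ is tight.

*$\mathcal K$ is stable under $P\mapsto P_{[t]}$.* Gluing at $t$ preserves continuity of paths, the marginals, and the martingale property on $[0,t]$. Let $t\le s<u$, and let $G_1$ and $G_2$ be bounded measurable functions of the path on $[0,t]$ and on $[t,s]$, respectively. Then
$$\mathbb E_{P_{[t]}}\big[(M_u^f-M_s^f)G_1G_2\big]=\mathbb E_P\big[(M^f_u-M^f_s)\,\mathbb E_P[G_1\mid X_t]\,G_2\big]=0 .$$
So $P_{[t]}\in\mathcal K$.

Being closed and tight, $\mathcal K$ is compact. It is therefore also closed for convergence of finite-dimensional distributions. For $P\in\mathcal K$ it contains every $P_{[R]}$, and hence the Markov cluster point given by Theorem 2(b). ∎

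For $a=0$, Corollary 12 represents every such solution of the continuity equation by a Markov measure on integral curves of $b$.

It also applies to the marginals of an Itô process $dZ=\beta\,dt+\sigma\,dW$ with $\mathbb E\int_0^1(|\beta|+|\sigma|^2)\,dt<\infty$. By Itô's formula, these solve the equation with
$$b(t,x)=\mathbb E[\beta_t\mid Z_t=x],\qquad a(t,x)=\mathbb E[\sigma_t\sigma_t^{\top}\mid Z_t=x].$$
Thus the "Markovian projection" of $Z$, in the sense of Gyöngy [Gy] and Brunick–Shreve [BS], can always be chosen to be a Markov process.

## References

[ABG] S. Athreya, V. S. Borkar, N. Gadhiwala, *Controlled martingale problems and their Markov mimics*, arXiv:2309.00488.

[BCR] L. Beznea, I. Cîmpean, M. Röckner, *Regularization of the superposition principle: Potential theory meets Fokker–Planck equations*, arXiv:2603.05174.

[BHS] M. Beiglböck, M. Huesmann, F. Stebegg, *Root to Kellerer*, Séminaire de Probabilités XLVIII (2016); arXiv:1507.07690.

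[BJ1] C. Boubel, N. Juillet, *The Markov-quantile process attached to a family of marginals*, J. Éc. polytech. Math. 9 (2022), 1–62; arXiv:1804.10514.

[BJ2] C. Boubel, N. Juillet, *On absolutely continuous curves in the Wasserstein space over $\mathbb R$ and their representation by an optimal Markov process*, arXiv:2105.02495.

[BS] G. Brunick, S. Shreve, *Mimicking an Itô process by a solution of a stochastic differential equation*, Ann. Appl. Probab. 23 (2013), 1584–1628.

[Do] J. L. Doob, *Generalized sweeping-out and probability*, J. Funct. Anal. 2 (1968), 207–225.

[EH] J. Elton, T. P. Hill, *Fusions of a probability distribution*, Ann. Probab. 20 (1992), 421–454.

[Gy] I. Gyöngy, *Mimicking the one-dimensional marginal distributions of processes having an Itô differential*, Probab. Theory Related Fields 71 (1986), 501–516.

[HR] F. Hirsch, B. Roynette, *On $\mathbb R^d$-valued peacocks*, ESAIM Probab. Stat. 17 (2013), 444–454.

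[Ju] N. Juillet, *Peacocks parametrised by a partially ordered set*, Séminaire de Probabilités XLVIII (2016).

[Ke] H. G. Kellerer, *Markov-Komposition und eine Anwendung auf Martingale*, Math. Ann. 198 (1972), 99–122.

[KK] T. Kamae, U. Krengel, *Stochastic partial ordering*, Ann. Probab. 6 (1978), 1044–1049.

[KKO] T. Kamae, U. Krengel, G. L. O'Brien, *Stochastic inequalities on partially ordered spaces*, Ann. Probab. 5 (1977), 899–912.

[Le] A. Ley, *On the Markov transformation of Gaussian processes*, arXiv:2412.10001.

[Li] S. Lisini, *Characterization of absolutely continuous curves in Wasserstein spaces*, Calc. Var. Partial Differential Equations 28 (2007), 85–120.

[Mi] T. Miller, *Polish spaces of causal curves*, arXiv preprint (2016); J. Geom. Phys. 116 (2017).

[Na] I. Namioka, *Separate continuity and joint continuity*, Pacific J. Math. 51 (1974), 515–531.

[PRS] G. Pammer, B. A. Robinson, W. Schachermayer, *A regularized Kellerer theorem in arbitrary dimension*, Ann. Appl. Probab. 35 (2025), 749–778; arXiv:2210.13847.

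[St] V. Strassen, *The existence of probability measures with given marginals*, Ann. Math. Statist. 36 (1965), 423–439.

[Tr] D. Trevisan, *Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients*, Electron. J. Probab. 21 (2016), paper 22.
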